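\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introtrees}{Theorem~\ref{trees}}
\newtheorem*{introcor}{Corollary~\ref{consequences}}
\newtheorem*{intromark}{Theorem~\ref{markings}}
\newtheorem*{introfine}{Theorem~\ref{fine}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\ch}{\lvert\chi\rvert}

\title{Curve graphs are uniformly close to averages of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We map the curve graph of a finite type surface to a random tree so that no distance shrinks, and so that the amount by which any given distance grows has an exponential tail. The constants do not depend on the surface. This is strictly stronger than uniform hyperbolicity. It implies that curve graphs embed in $L^1$ with a universal additive error, and that they have property A uniformly. The main step is a surface-independent form of the bounded geodesic image theorem for projections to markings. In contrast, we show that the fine curve graph contains every separable hyperbolic space, up to scaling and a bounded additive error.
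\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures. We assume that $3g-3+p\geq 2$, and we put $\ch=2g-2+p$. A \textit{curve} is a simple closed curve bounding neither a disc nor a once-punctured disc, or the isotopy class of one. The \textit{curve graph} $\C(S)$ has a vertex for each class and an edge for each pair of distinct classes with disjoint representatives. Its vertex set is $\C_0(S)$ and its metric is $d$. Geometric intersection number is denoted by $i$. A constant is \textit{universal} if it depends neither on $S$ nor on any curves under discussion. Until Section~\ref{sec:fine}, the constants implied by the notation $O(\cdot)$ are universal.

Masur and Minsky proved that $\C(S)$ is hyperbolic \cite{MM1}. The constant was later found to be independent of the surface.

\begin{thm}[\cite{Aougab,Bowditch,CRS,HPW}]
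\label{hyp}
There is a universal $\delta$ such that $\C(S)$ is $\delta$-hyperbolic.
\end{thm}

Webb \cite{Webb} showed that the constant in the bounded geodesic image theorem of \cite{MM2} can be bounded in terms of $\delta$, so that it is universal too. This raises the question of how much of the large-scale geometry of $\C(S)$ is independent of $S$.

Hyperbolicity says that any four points can be placed in a tree with bounded error. It gives little global control of a graph of infinite valence, since every connected graph embeds coarsely in a hyperbolic one. For a fixed surface much more is known. The curve graph has property A by Kida \cite{Kida}, has finite asymptotic dimension by Bell--Fujiwara \cite{BF}, and embeds quasi-isometrically in a finite product of trees by Hume \cite{Hume}. These results rest on the finiteness theorems for tight geodesics \cite{Tight}, and their constants depend on $S$. Bestvina--Bromberg \cite{BB} bound the dimension linearly in $\ch$. No universal bound on the dimension is possible, because each $\mathbb{H}^n$ embeds quasi-isometrically in some curve graph \cite{LS}.

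We show that, after averaging, the whole curve graph is nevertheless a tree up to a universal additive error.

\begin{introtrees}
There is a universal $C$ with the following property. For every $S$ there is a random simplicial tree $T$, with a map $\C_0(S)\to T$, such that for all curves $\beta,\gamma$ we have $d_T(\beta,\gamma)\geq d(\beta,\gamma)$ almost surely, and
\[
\mathbb{P}\bigl(d_T(\beta,\gamma)\geq d(\beta,\gamma)+n\bigr)\leq Ce^{-n/C}\qquad\text{for all }n\geq 0.
\]
\end{introtrees}

Here $d_T(\beta,\gamma)$ is the distance between the images of $\beta$ and $\gamma$. The statement contains Theorem~\ref{hyp}: given four curves, some sample of $T$ approximates all six distances. The next three consequences do not follow from hyperbolicity.

\begin{introcor}
There is a universal $C$ such that the following hold for every $S$.
\begin{enumerate}
\item There is a map $F\colon\C_0(S)\to L^1\cap L^2$ with
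\[
d(\beta,\gamma)\leq\|F(\beta)-F(\gamma)\|_1=\|F(\beta)-F(\gamma)\|_2^2\leq d(\beta,\gamma)+C.
\]
\item For each integer $R\geq1$ there are probability measures $a_\beta$ on $\C_0(S)$, supported within distance $R+C$ of $\beta$, with $\|a_\beta-a_\gamma\|_1\leq C\,d(\beta,\gamma)/R$.
\item Any $n\geq2$ curves can be mapped to $\lceil 2\log_2 n\rceil$ trees $T_j$ so that $d\leq\min_j d_{T_j}\leq d+C$.
\end{enumerate}
\end{introcor}

By (1), no sequence of expanders embeds coarsely and uniformly in curve graphs, however quickly the surfaces grow. Part (2) is property A with constants independent of the surface.

Random trees that dominate a metric were introduced by Bartal \cite{Bartal}. For hyperbolic spaces they were constructed by Krauthgamer--Lee \cite{KL} under a doubling hypothesis, and by Gartland \cite{Gartland} when the boundary has finite Nagata dimension; see also \cite{AM}. We follow these authors in building the tree from random partitions at all scales. Their hypotheses do not hold uniformly for curve graphs, so we need another source of partitions.

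We find it in the last section of \cite{Webb}. There a curve $\beta$ is projected to a filling graph $\Gamma_\alpha(\beta)$, made of a fixed curve $\alpha$ and one arc from each parallel class of $\beta-\alpha$. Webb bounds the image of a geodesic far from $\alpha$ by a constant depending on $S$. We prove that, a universal distance from $\alpha$, any two of the projections have a filling subgraph in common. This may be compared with the nesting arguments for train tracks in \cite{MM1}.

\begin{intromark}
There is a universal $C$ with the following property. Suppose that a geodesic from $\beta$ to $\gamma$ stays at distance at least $C$ from $\alpha$. Then $\beta$ and $\gamma$ have representatives, each in minimal position with $\alpha$, that share an arc $t$ such that $\alpha\cup t$ fills $S$.
\end{intromark}

A filling graph has rank greater than $\ch$, while a system of disjoint arcs has only $O(\ch)$ parallel classes. So the common part is a \textit{definite proportion} of each projection, and the dependence on $S$ cancels. In Section~\ref{sec:shared} we obtain such a proportion at every distance from $\alpha$. In Section~\ref{sec:proof} a convexity argument in Hilbert space raises the proportion to nearly one.

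The last section treats the \textit{fine curve graph} $\C^\dagger(\Sigma)$ of Bowden--Hensel--Webb \cite{BHW}, whose vertices are actual curves and not isotopy classes. Its hyperbolicity comes from the uniform hyperbolicity of close relatives of the graphs $\C(S)$. For this graph the opposite of Theorem~\ref{trees} is true.

\begin{introfine}
Let $\Sigma$ be a closed orientable surface of genus at least two. There is $C=C(\Sigma)$ such that, for every separable Gromov hyperbolic metric space $X$ and every sufficiently small $a>0$, some map $\Psi\colon X\to\C^\dagger(\Sigma)$ satisfies
\[
\bigl|d^\dagger(\Psi(x),\Psi(y))-a\,d_X(x,y)\bigr|\leq C\qquad\text{for all }x,y\in X.
\]
In particular $\C^\dagger(\Sigma)$ does not embed coarsely in Hilbert space.
\end{introfine}

\section{Tricorns and strips}

We use the standard facts that two curves in minimal position form no bigon, that their lifts to the universal cover cross at most once, and that minimal position is unique up to ambient isotopy.

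A compact connected subcomplex $X\subset S$ \textit{fills} if each complementary component is a disc with at most one puncture. In that case $\pi_1X\to\pi_1S$ is onto, so its image needs at least $\ch+1\geq3$ generators. If $X$ neither fills nor lies in a disc with at most one puncture, then a regular neighbourhood of $X$ has an essential boundary component.

\subsection{Tricorns}

Let $G\subset S$ be a finite embedded graph of valence at most four. We say that $G$ \textit{carries} a curve if the curve is homotopic to a closed edge path that uses each edge at most twice. We regard a curve as a graph carrying itself. If $G$ and $G'$ are two such graphs whose union is a finite graph, let $v(G,G')$ be the number of points of $G\cap G'$ at which $G\cup G'$ has valence at least three.

\begin{lem}
\label{vertices}
If $G$ carries $\sigma$ and $G'$ carries $\sigma'$, then $i(\sigma,\sigma')\leq16\,v(G,G')$. In particular, $v(G,G')=O(1)$ implies $d(\sigma,\sigma')=O(1)$.
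\end{lem}

\begin{proof}
Push the two paths apart along the edges of $G\cup G'$. They then cross only near the points counted by $v(G,G')$. Each path passes such a point at most four times, and two passages need cross at most once. The second statement follows from $d\leq 2i+1$, see \cite[Lemma 2.1]{MM1}.
\end{proof}

\begin{defn}
Let $\alpha,\beta$ be curves in minimal position. A \textit{tricorn} of $(\alpha,\beta)$ is a graph $J\cup u$, where $J\subset\alpha$ and $u\subset\beta$ are arcs, $|J\cap u|=3$, and the endpoints of $u$ lie in $J$.
\end{defn}

Tricorns are a variant of the unicorns of \cite{HPW}, the loops of \cite{Webb} and the bicorns of Przytycki--Sisto \cite{PS}. The third corner is there to cope with punctures.

\begin{lem}
\label{essential}
Every tricorn carries a curve.
\end{lem}

\begin{proof}
A tricorn has rank two, so it does not fill. An essential boundary component of its neighbourhood is carried. Hence it is enough to show that $J\cup u$ does not lie in a disc with at most one puncture.

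Suppose it does. A lift of $u$ crosses three distinct lifts of $\alpha$. These are translates of one another under the fundamental group of the disc, so the disc has a puncture. Choose a finite area hyperbolic metric, and let this group act on the upper half-plane by integer translations. The three lifts of $\alpha$ straighten to disjoint semicircles of equal radius, which bound disjoint half-discs. The lift of $\beta$ has an ideal endpoint in each of the three half-discs, which is impossible.
\end{proof}

For an arc $J\subset\alpha$ with $|J\cap\beta|\geq3$, let $\Theta(J,\beta)$ be the set of curves carried by tricorns $J\cup u$ with $u\subset\beta$. It is non-empty, since $u$ may run through any three points of $J\cap\beta$ that are consecutive along $\beta$. We may always assume that the endpoints of $J$ miss the other curves in play. Let $\Theta(\alpha,\beta)$ be the union of $\{\alpha,\beta\}$ and all the sets $\Theta(J,\beta)$. Trimming $J$ to the outermost points of $J\cap u$ does not change the carried curves, so $\Theta(\alpha,\beta)=\Theta(\beta,\alpha)$.

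\begin{lem}
\label{intervals}
The set $\Theta(J,\beta)$ has diameter $O(1)$, and it moves by $O(1)$ when $J$ is enlarged to contain one more point of $\beta$. It is within $O(1)$ of $\beta$ if $|J\cap\beta|=3$, and within $O(1)$ of $\alpha$ if $J\supset\alpha\cap\beta$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{vertices}. Two tricorns on the same $J$ have $v\leq6$. Suppose $J'\supset J$ contains one more point of $\beta$. An arc of $\beta$ through four consecutive points of $J'\cap\beta$ meets $J$ at least three times. So it gives tricorns on $J$ and on $J'$ with $v\leq4$. In the last two cases a tricorn $G$ on $J$ has $v(G,\beta)\leq3$ and $v(G,\alpha)\leq3$ respectively.
\end{proof}

\begin{lem}
\label{geodesic}
The Hausdorff distance between $\Theta(\alpha,\beta)$ and any geodesic $[\alpha,\beta]$ is $O(1)$.
\end{lem}

\begin{proof}
As in \cite{PS}, we use the following criterion \cite[Proposition 3.1]{Bowditch}. Suppose that each pair of vertices $x,y$ of a connected graph is assigned a connected subgraph $L(x,y)$ containing both. Suppose that $L(x,y)$ has diameter at most $h$ when $d(x,y)\leq1$, and that $L(x,y)$ lies in the $h$-neighbourhood of $L(x,z)\cup L(z,y)$ for all $x,y,z$. Then the Hausdorff distance from $L(x,y)$ to any geodesic $[x,y]$ is bounded in terms of $h$.

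By Lemma~\ref{intervals}, a neighbourhood of $\Theta(\alpha,\beta)$ of universal radius spans a connected subgraph $L(\alpha,\beta)$. If $i(\alpha,\beta)\leq2$ then $\Theta(\alpha,\beta)=\{\alpha,\beta\}$ has diameter $O(1)$.

For the last condition, put $\alpha,\beta,\gamma$ pairwise in minimal position without triple points. Let $G=J\cup u$ be a tricorn of $(\alpha,\beta)$. If $|\gamma\cap G|\leq4$ then $v(G,\gamma)\leq4$. Otherwise take an arc of $\gamma$ through five consecutive points of $\gamma\cap G$. Three of them lie on $J$, or three lie on $u$. This gives a tricorn $G'$ of $(\alpha,\gamma)$ or of $(\beta,\gamma)$ with $v(G,G')\leq8$. Now apply Lemma~\ref{vertices}.
\end{proof}

The next estimate is due to Aougab \cite{Aougab} and Bowditch \cite{Bowditch}. It is what allows us to lose a factor of $\ch$ in intersection numbers, so we include a proof.

\begin{lem}
\label{linear}
If $i(\alpha,\beta)\leq N\ch$ with $N\geq1$, then $d(\alpha,\beta)=O(1+\log N)$.
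\end{lem}

\begin{proof}
We may assume $i(\alpha,\beta)\geq3$. Start with an arc $J\subset\alpha$ containing $\alpha\cap\beta$. If $n=|J\cap\beta|\geq5$, cut $J$ into two arcs, each containing at most $3n/5$ of these points. Among five points of $J\cap\beta$ that are consecutive along $\beta$, three lie in the same piece $J'$. By Lemma~\ref{vertices}, $\Theta(J',\beta)$ is within $O(1)$ of $\Theta(J,\beta)$. Replace $J$ by $J'$ and repeat.

After $O(1+\log N)$ steps we have $n\leq4$ or $16n<\ch$. Any $\sigma\in\Theta(J,\beta)$ has $i(\sigma,\beta)\leq16n$. Two curves that fill meet at least $\ch$ times, so in both cases $d(\sigma,\beta)=O(1)$.
\end{proof}

\subsection{Strips}

From now on we fix a base curve $\alpha$ and keep every other curve in minimal position with it. Write
\[
|\beta|=d(\alpha,\beta),\qquad(\beta|\gamma)=\tfrac12\bigl(|\beta|+|\gamma|-d(\beta,\gamma)\bigr).
\]
We enlarge $\delta$ so that $\delta\geq1$ and $(\beta|\gamma)\geq\min\{(\beta|\sigma),(\sigma|\gamma)\}-\delta$ for all $\beta,\gamma,\sigma$. Recall that $(\beta|\gamma)=d(\alpha,[\beta,\gamma])+O(1)$.

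A \textit{segment} is a subarc of a curve with both endpoints on $\alpha$; we allow a single point. Two segments, possibly directed, are \textit{equivalent} if one is taken to the other by a homeomorphism of $S$ that preserves $\alpha$ and is isotopic to the identity.

\begin{defn}
For a segment $t$, let $\Theta(t)$ be the finite set of curves carried by tricorns $J\cup u$ with $J\subset\alpha$ and $u\subset t$. The \textit{depth} of $t$ is the maximum of $|\sigma|$ over $\sigma\in\Theta(t)$, and is $0$ if this set is empty.
\end{defn}

Equivalent segments have the same set $\Theta(t)$.

Let $A$ be either $\alpha$ or a subarc of $\alpha$. Let $s$ be either a curve meeting $A$ or a segment with endpoints in the interior of $A$. In the second case, prolong $s$ very slightly, so that there are four corners at each point of $A\cap s$. The graph $A\cup s$ then has $e\in\{0,2,4\}$ free ends. A \textit{gap} of $(A,s)$ is the closure of a component of $A-s$. A \textit{region} is a component of $S-(A\cup s)$. A \textit{square} is a region that is an unpunctured disc with four corners and no free end.

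\begin{lem}
\label{corners}
The regions that are not squares have at most $48\ch$ corners in total. If $A$ and $s$ are both closed, they have at most $12\ch$.
\end{lem}

\begin{proof}
Let $n=|A\cap s|$, and let $c(R)$ be the number of corners of a region $R$. The graph has Euler characteristic $e/2-n$ and there are $4n$ corners. Hence
\[
\sum_R\bigl(c(R)/4-\chi(R)\bigr)=\ch+e/2.
\]
Squares contribute zero. As there are no bigons, any other region without a free end contributes at least $c(R)/12$. The remaining regions number at most $e$, and each contributes at least $c(R)/12-1$. So the total in question is at most $12(\ch+3e/2)$. Finally, $\ch\geq2$.
\end{proof}

A \textit{chain} is a sequence of distinct gaps $K_0,\dots,K_n$, with $n\geq0$, together with a square between each consecutive pair. The sides of these squares in $s$ form two paths, the \textit{rails}. A \textit{core} of the chain is an arc that runs from the interior of $K_0$ to the interior of $K_n$, crosses each square once, and forms no bigon with $\alpha$. A maximal chain is a \textit{strip}.

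Squares cannot close up into a cycle. Such a cycle would be an annulus with closed rails, which would force $s$ to be a curve and $S$ to be a torus. Therefore every gap lies in exactly one strip. Each strip has two \textit{ends}, where an end is a gap together with a side of it on which there is no square.

\begin{lem}
\label{rails}
Each rail of a chain is a segment of $s$. It is equivalent to every core of the chain, by a homeomorphism that respects the direction of the chain.
\end{lem}

\begin{proof}
A rail is a locally injective path in $s$. If it were not injective, it would run all the way round $s$ with the chain on one fixed side, and a gap would be repeated. So the rail is embedded, and the part of the chain between the rail and a core is an embedded rectangle. There are no bigons, so $\alpha$ meets this rectangle in arcs running from the rail to the core. Push the rail across the rectangle along these arcs.
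\end{proof}

\section{Shared arcs}
\label{sec:shared}

Throughout this section $k\geq1$ is an integer.

\begin{lem}
\label{common}
There is a universal $C_1$ such that, if $(\beta|\gamma)\geq k+C_1$, then $\beta$ and $\gamma$ contain equivalent segments of depth at least $k$.
\end{lem}

\begin{proof}
We shall choose a large universal $D$, and then $C_1$ large in terms of $D$. Note that $|\beta|,|\gamma|\geq k+C_1$. By Lemma~\ref{intervals} there are arcs $I\subset J\subset\alpha$ such that
\begin{align*}
|\sigma|&=k+D+O(1)&&\text{for }\sigma\in\Theta(I,\beta),\\
k\leq|\sigma|&\leq k+O(1)&&\text{for }\sigma\in\Theta(J,\beta).
\end{align*}
Any segment of $\beta$ that meets $J$ three times has depth at least $k$. This settles the case $\beta=\gamma$. In the remaining case, put $\alpha,\beta,\gamma$ pairwise in minimal position without triple points.

Choose a tricorn $G_I=I\cup s$ with $s\subset\beta$, and a tricorn $G_J=J\cup s_0$ with $s_0\subset s$. The curves they carry are at least $D-O(1)$ apart. By Lemmas~\ref{vertices}, \ref{essential} and~\ref{linear}, we can fix $D$ so that
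\begin{equation}
\label{notricorn}
\text{no tricorn $H$ has both }v(H,G_I)\leq100\ch\text{ and }v(H,G_J)\leq100\ch.
\end{equation}

We first find an arc of $\gamma$ that misses $s$ and meets $I$ three times. For large $C_1$ the curve $\gamma$ is far from $\Theta(I,\beta)$, so $|\gamma\cap G_I|\geq9$. Take nine points of $\gamma\cap G_I$ that are consecutive along $\gamma$. Suppose three of them lie on $s$. Then some tricorn $H$ of $(\beta,\gamma)$ has $v(H,G_I)\leq12$. Lemma~\ref{geodesic} gives $d(\alpha,[\beta,\gamma])\leq k+D+O(1)$, which is false for large $C_1$. So at most two of the nine points lie on $s$, and some three consecutive ones lie on $I$. Let $u\subset\gamma$ be the arc from the first of these three to the last. It is disjoint from $s$.

Call a gap of $(J,s)$ \textit{good} if there are squares on both of its sides, and \textit{bad} otherwise. By Lemma~\ref{corners} there are at most $48\ch$ bad gaps. We claim that an interior point of $u$ lies in a good gap. Suppose not.
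\begin{itemize}
\item If $|u\cap J|\leq96\ch+2$, put $H=I\cup u$.
\item Otherwise take $96\ch+1$ points of $u\cap J$ that are interior to $u$ and consecutive along it. Three of them lie in one bad gap $K$. So the arc through these points has a subarc $u'$ for which $H=K\cup u'$ is a tricorn.
\end{itemize}
In both cases the arc of $\gamma$ in $H$ misses $s$ and meets $J$ at most $96\ch+2$ times. Hence $v(H,G_I)$ and $v(H,G_J)$ are at most $96\ch+7\leq100\ch$. This contradicts \eqref{notricorn} and proves the claim.

The arc $u$ misses $s$, forms no bigon with $\alpha$, and has its endpoints on $J$. So it runs across both of the squares adjacent to the good gap. Thus $\gamma$ contains a core of a chain of two squares of $(J,s)$. By Lemma~\ref{rails} this core is equivalent to a rail, which is a segment of $\beta$ meeting $J$ three times.
\end{proof}

Call a strip \textit{long} if its rails, or equivalently its cores, have depth at least $k$.

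\begin{lem}
\label{long}
There is a universal $C_2$ such that, if a segment $t$ has depth at least $k+C_2$, then $t$ together with the long strips of $(\alpha,t)$ fills $S$. In particular there are at least $\ch+1$ long strips.
\end{lem}

\begin{proof}
Let $\beta$ be a curve containing $t$. Choose a tricorn $G_I=I\cup t_1$, with $t_1\subset t$, that carries a curve at distance at least $k+C_2$ from $\alpha$. Using Lemma~\ref{intervals}, enlarge $I$ to an arc $J$ such that $k\leq|\sigma|\leq k+O(1)$ for all $\sigma\in\Theta(J,\beta)$. Choose a tricorn $G_J=J\cup t_2$ with $t_2\subset t_1$.

If a strip has three gaps contained in $J$, then its rails meet $J$ at least three times, so it is long. Each strip accounts for four corners of regions that are not squares, so there are at most $12\ch$ strips by Lemma~\ref{corners}. Therefore at most $24\ch+2$ gaps meet $J$ and lie in strips that are not long.

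List the strips so that the long ones come first, and let $L$ be the number of long ones. Let $X_j$ be the union of $t$ and the first $j$ strips. It is homotopy equivalent to a connected graph of rank $j$.

Suppose that $X_L$ does not fill. Let $j\geq L$ be least such that $X_j$ lies in no disc with at most one puncture. Such a $j$ exists because the last $X_j$ contains $\alpha$. If $j>L$, then the image of $\pi_1X_{j-1}$ in $\pi_1S$ is cyclic, so that of $\pi_1X_j$ is generated by two elements. Whether or not $j>L$, it follows that $X_j$ does not fill.

A thin regular neighbourhood of $X_j$ therefore has an essential boundary component $\sigma$. This curve misses $t$ and the long strips, and it meets every other gap at most twice. So it meets each of $G_I$ and $G_J$ at most $48\ch+4$ times. By Lemmas~\ref{vertices} and~\ref{linear}, the curves carried by $G_I$ and $G_J$ all lie within $O(1)$ of $\sigma$. This is a contradiction for large $C_2$. Hence $X_L$ fills, and $L\geq\ch+1$.
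\end{proof}

\begin{thm}
\label{markings}
There is a universal $C$ with the following property. Suppose that a geodesic from $\beta$ to $\gamma$ stays at distance at least $C$ from $\alpha$. Then $\beta$ and $\gamma$ have representatives, each in minimal position with $\alpha$, that share an arc $t$ such that $\alpha\cup t$ fills $S$.
\end{thm}

\begin{proof}
For large $C$ we have $(\beta|\gamma)\geq1+C_1+C_2$. By Lemma~\ref{common} we can move $\beta$ so that it shares with $\gamma$ a segment $t$ of depth at least $1+C_2$. By Lemma~\ref{long}, the union of $\alpha\cup t$ with some squares fills. Squares are discs, so $\alpha\cup t$ fills.
\end{proof}

We now record the long strips of a curve as a measure. Let $u$ be a directed segment of depth at least $k$, and let $u_0$ be its shortest initial segment of depth at least $k$. The \textit{label} of $u$ is the uniform probability measure on $\{\sigma\in\Theta(u_0):|\sigma|\geq k\}$. It is unchanged if $u$ is extended forwards or replaced by an equivalent directed segment. The label of an end of a long strip is the label of a core directed away from that end.

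Let $\mu^k_\beta$ be the sum of the labels of all the ends of long strips of $(\alpha,\beta)$. If $\beta$ misses $\alpha$, put $\mu^k_\beta=0$. This measure on $\C_0(S)$ depends only on the isotopy class of $\beta$.

\begin{prop}
\label{measures}
Let $C_0=C_1+C_2$.
\begin{enumerate}
\item The total mass of $\mu^k_\beta$ is at most $6\ch$.
\item If $\mu^k_\beta(\sigma)>0$, then $(\beta|\sigma)\geq k-O(1)$.
\item If $(\beta|\gamma)\geq k+C_0$, then $\sum_\sigma\min\{\mu^k_\beta(\sigma),\mu^k_\gamma(\sigma)\}\geq2\ch-4$.
\end{enumerate}
\end{prop}

\begin{proof}
Each end accounts for two corners, so (1) follows from Lemma~\ref{corners}. For (2), Lemma~\ref{rails} gives $\sigma\in\Theta(\alpha,\beta)$. By Lemma~\ref{geodesic}, $\sigma$ is within $O(1)$ of $[\alpha,\beta]$. Also $|\sigma|\geq k$, and (2) follows.

We turn to (3). By Lemma~\ref{common} we may assume that $\beta$ and $\gamma$ share a segment $t$ of depth at least $k+C_2$. By Lemma~\ref{long} the long strips of $(\alpha,t)$ have at least $2\ch+2$ ends.

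A few of these may be ends only because $t$ stops. Ignore the prolongation of $t$, so that each endpoint of $t$ has a \textit{free side}, namely the side of $\alpha$ on which $t$ does not continue. Consider an end, given by a gap $K$ and a side of $K$. Call it \textit{exceptional} if one of the following holds.
\begin{itemize}
\item[(a)] An endpoint of $K$ is an endpoint of $t$, and the given side is its free side.
\item[(b)] The region on the given side is a disc bounded by $K$, two arcs of $t$, and an arc of $\alpha$ that has an endpoint of $t$ in its interior.
\end{itemize}
Each endpoint of $t$ is responsible for at most two ends of type (a) and one of type (b). So at least $2\ch-4$ ends of long strips are not exceptional. Let $\nu$ be the sum of their labels. Since $\nu$ depends only on $t$, it is enough to prove that $\mu^k_\beta\geq\nu$; the same argument then applies to $\gamma$.

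Take one of these ends, with gap $K$. The curve $\beta$ divides $K$ into gaps of $(\alpha,\beta)$. We claim that one of them, $K'$, has no square of $(\alpha,\beta)$ on the given side. Otherwise the squares on that side fit together to form a rectangle with base $K$. The arcs of $\beta$ between adjacent squares start at interior points of $K$, so they are not in $t$. The two outer arcs are in $t$, because (a) fails. Thus the rectangle is a region of $(\alpha,t)$. A point of $t$ in the interior of the side opposite $K$ would be an endpoint of $t$, and there is no such point because (b) fails. So the rectangle is a square of $(\alpha,t)$. This contradicts the definition of an end, and proves the claim.

Hence $K'$, with the given side, is an end of a strip of $(\alpha,\beta)$. The curve $\beta$ meets each square of $(\alpha,t)$ in arcs that join its two gaps. It follows that the strip starting at $K'$ runs through the whole of the strip of $(\alpha,t)$ starting at $K$. So an initial segment of its core is a core of the latter strip. Therefore it is long, and the two ends have the same label. Distinct ends for $(\alpha,t)$ give distinct ends for $(\alpha,\beta)$, and so $\mu^k_\beta\geq\nu$.
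\end{proof}

\section{The proof}
\label{sec:proof}

The only surfaces under consideration with $\ch=2$ are $S_{1,2}$ and $S_{2,0}$. Their curve graphs are isomorphic to those of $S_{0,5}$ and $S_{0,6}$, see \cite{Luo}. So in this section we assume that $\ch\geq3$. Then $2\ch-4\geq\frac23\ch$, and Proposition~\ref{measures} gives an overlap of at least one ninth of the largest possible mass. We now improve this proportion.

Put $\epsilon=(\log2)/\delta$ and $V_k=\{\beta:|\beta|\geq k+C_0\}$.

\begin{lem}
\label{smooth}
There are probability measures $p^k_\beta$ on $\C_0(S)$, for $k\geq1$ and $\beta\in V_k$, and a universal integer $C_3\geq0$, such that the following hold for all $\beta,\gamma\in V_k$.
\begin{enumerate}
\item If the supports of $p^k_\beta$ and $p^k_\gamma$ meet, then $(\beta|\gamma)\geq k-C_3$.
\item $\|p^k_\beta-p^k_\gamma\|_1=O\bigl(e^{-\epsilon((\beta|\gamma)-k)/2}\bigr)$.
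\end{enumerate}
\end{lem}

\begin{proof}
Let $q(\beta,\gamma)=e^{-\epsilon(\beta|\gamma)}$ for $\beta\neq\gamma$, and let $q(\beta,\beta)=0$. Then $q(\beta,\gamma)\leq2\max\{q(\beta,\sigma),q(\sigma,\gamma)\}$. By Frink's lemma \cite{Frink} there is a metric $\rho$ on $\C_0(S)$ with
\begin{equation}
\label{frink}
q/4\leq\rho\leq q.
\end{equation}

Fix $k$, and put $r_k=\frac18e^{-\epsilon(k+C_0)}$. Define vectors in $\ell^2(\C_0(S))$ by $f_\beta=(\mu^k_\beta/6\ch)^{1/2}$. By Proposition~\ref{measures} we have $\|f_\beta\|\leq1$, and $\langle f_\beta,f_\gamma\rangle\geq1/9$ whenever $(\beta|\gamma)\geq k+C_0$.

For $\beta\in V_k$ and $0\leq r\leq r_k$, let $Q_r(\beta)$ be the closed convex hull of $\{f_\eta:\rho(\beta,\eta)\leq r\}$. By \eqref{frink}, any two such curves $\eta,\eta'$, equal or not, have $(\eta|\eta')\geq k+C_0$. Hence every vector in $Q_r(\beta)$ has squared norm in $[1/9,1]$. Let $w_r(\beta)$ be the vector of least norm in $Q_r(\beta)$. By convexity,
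\begin{equation}
\label{convex}
\|w-w_r(\beta)\|^2\leq\|w\|^2-\|w_r(\beta)\|^2\qquad\text{for all }w\in Q_r(\beta).
\end{equation}
The function $m(r)=\|w_r(\beta)\|^2$ is non-increasing. By \eqref{convex}, the map $r\mapsto w_r(\beta)$ is continuous wherever $m$ is, so it is measurable. It defines a vector $W_\beta$ in $L^2([0,r_k]\times\C_0(S))$, where the interval has normalized Lebesgue measure. This vector is non-negative, and $1/3\leq\|W_\beta\|\leq1$.

Let $\gamma\in V_k$ and $h=\rho(\beta,\gamma)$. We claim that
\begin{equation}
\label{holder}
\|W_\beta-W_\gamma\|^2\leq12h/r_k.
\end{equation}
This is clear if $h>r_k/2$. Otherwise, for $h\leq r\leq r_k-h$, both $Q_r(\beta)$ and $Q_r(\gamma)$ contain $Q_{r-h}(\beta)$ and are contained in $Q_{r+h}(\beta)$. So $w_r(\beta)$ and $w_r(\gamma)$ lie in $Q_{r+h}(\beta)$ and have squared norm at most $m(r-h)$. Comparing each with $w_{r+h}(\beta)$ by \eqref{convex}, we obtain
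\[
\|w_r(\beta)-w_r(\gamma)\|^2\leq4\bigl(m(r-h)-m(r+h)\bigr).
\]
The integral of the right side over $[h,r_k-h]$ telescopes, and is at most $8h$. The left side is always at most $2$, so the remaining values of $r$ contribute at most $4h$. This proves \eqref{holder}.

Now define
\[
p^k_\beta(\sigma)=\frac{1}{r_k\|W_\beta\|^2}\int_0^{r_k}w_r(\beta)(\sigma)^2\,dr.
\]
By the Cauchy--Schwarz inequality,
\[
\|p^k_\beta-p^k_\gamma\|_1\leq2\left\|\frac{W_\beta}{\|W_\beta\|}-\frac{W_\gamma}{\|W_\gamma\|}\right\|\leq12\,\|W_\beta-W_\gamma\|.
\]
With \eqref{frink} and \eqref{holder}, this gives (2).

If $p^k_\beta(\sigma)>0$, then $\mu^k_\eta(\sigma)>0$ for some $\eta$ with $(\beta|\eta)\geq k+C_0$. Proposition~\ref{measures}(2) and hyperbolicity give $(\beta|\sigma)\geq k-O(1)$. A second use of hyperbolicity gives (1).
\end{proof}

\begin{thm}
\label{trees}
There is a universal $C$ with the following property. For every $S$ there is a random simplicial tree $T$, with a map $\C_0(S)\to T$, such that for all curves $\beta,\gamma$ we have $d_T(\beta,\gamma)\geq d(\beta,\gamma)$ almost surely, and
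\[
\mathbb{P}\bigl(d_T(\beta,\gamma)\geq d(\beta,\gamma)+n\bigr)\leq Ce^{-n/C}\qquad\text{for all }n\geq 0.
\]
\end{thm}

\begin{proof}
We sample from all the measures $p^k_\beta$ at once, in the manner of Kleinberg--Tardos \cite{KT}. Take a Poisson process on $\C_0(S)\times[0,1]\times[0,\infty)$ whose intensity is the product of counting measure and Lebesgue measure. Among its points $(\sigma,x,y)$ with $x<p^k_\beta(\sigma)$, choose the one with least $y$, and put $Z^k_\beta=\sigma$. Then $Z^k_\beta$ has law $p^k_\beta$.

We have $Z^k_\beta=Z^k_\gamma$ whenever the first point under the graph of $\max\{p^k_\beta,p^k_\gamma\}$ is also under the graph of $\min\{p^k_\beta,p^k_\gamma\}$. Therefore
\begin{equation}
\label{coupling}
\mathbb{P}(Z^k_\beta\neq Z^k_\gamma)\leq\|p^k_\beta-p^k_\gamma\|_1.
\end{equation}

For $\beta\neq\gamma$, let $h_0(\beta,\gamma)$ be the largest $k\geq0$ such that $\beta,\gamma\in V_j$ and $Z^j_\beta=Z^j_\gamma$ for all $1\leq j\leq k$. Put $h=\max\{0,h_0-C_3\}$. For distinct $\beta,\gamma,\sigma$ we have $h(\beta,\gamma)\geq\min\{h(\beta,\sigma),h(\sigma,\gamma)\}$. Lemma~\ref{smooth}(1) gives
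\[
h(\beta,\gamma)\leq(\beta|\gamma)\leq\min\{|\beta|,|\gamma|\}.
\]
For each curve $\beta$ take a path of length $|\beta|$. Identify the paths for $\beta$ and $\gamma$ along their initial subpaths of length $h(\beta,\gamma)$. The result is a rooted tree $T$, and we send $\beta$ to the far end of its path. Then $d_T(\beta,\gamma)=|\beta|+|\gamma|-2h(\beta,\gamma)$, so
\[
d_T(\beta,\gamma)-d(\beta,\gamma)=2\bigl((\beta|\gamma)-h(\beta,\gamma)\bigr)\geq0.
\]

Suppose that this difference is at least $n$, where $n\geq2(C_0+C_3+1)$. Then $j=h_0(\beta,\gamma)+1$ satisfies
\[
j\leq(\beta|\gamma)-n/2+C_3+1.
\]
In particular $\beta,\gamma\in V_j$, and so $Z^j_\beta\neq Z^j_\gamma$. Sum \eqref{coupling} over all $j$ in this range, using Lemma~\ref{smooth}(2). The sum is geometric, and it bounds the probability by $O(e^{-\epsilon n/4})$. Enlarging $C$ takes care of smaller $n$.
\end{proof}

\begin{cor}
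\label{consequences}
There is a universal $C$ such that the following hold for every $S$.
\begin{enumerate}
\item There is a map $F\colon\C_0(S)\to L^1\cap L^2$ with
\[
d(\beta,\gamma)\leq\|F(\beta)-F(\gamma)\|_1=\|F(\beta)-F(\gamma)\|_2^2\leq d(\beta,\gamma)+C.
\]
\item For each integer $R\geq1$ there are probability measures $a_\beta$ on $\C_0(S)$, supported within distance $R+C$ of $\beta$, with $\|a_\beta-a_\gamma\|_1\leq C\,d(\beta,\gamma)/R$.
\item Any $n\geq2$ curves can be mapped to $\lceil 2\log_2 n\rceil$ trees $T_j$ so that $d\leq\min_j d_{T_j}\leq d+C$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{trees} gives $d\leq\mathbb{E}\,d_T\leq d+O(1)$. Enumerate the curves. Name each vertex of $T$ by the pair $(\eta,j)$, where $j$ is its distance from the root and $\eta$ is the first curve whose path contains it.

For (1), let $\Omega$ be the underlying probability space. Let $F(\beta)$ be the function on $\Omega\times\C_0(S)\times\mathbb{N}$ that equals $1$ at the names of the non-root vertices on the path of $\beta$, and $0$ elsewhere. Both of the middle quantities in (1) are equal to $\mathbb{E}\,d_T(\beta,\gamma)$.

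For (2), fix a geodesic $[\alpha,\eta]$ for each $\eta$. Let $\pi$ send the vertex named $(\eta,j)$ to the point of $[\alpha,\eta]$ at distance $j$ from $\alpha$. If this vertex lies on the path of $\beta$, then $(\beta|\eta)\geq j$, so its image is within $|\beta|-j+O(1)$ of $\beta$. Choose $l$ uniformly from $\{1,\dots,R\}$, move $l$ steps from $\beta$ towards the root, stopping at the root if it is reached, and apply $\pi$. Let $a_\beta$ be the law of the result. Given $T$, the laws for $\beta$ and $\gamma$ differ in norm by at most $2d_T(\beta,\gamma)/R$. Now take expectations.

For (3), choose $C$ so that $\mathbb{P}(d_T>d+C)\leq1/2$ for each pair of curves, and take independent samples of $T$. A given pair fails in all of them with probability at most $n^{-2}$, and there are fewer than $n^2$ pairs.
\end{proof}

We remark that the only choice made in the construction of $T$ is the base curve. So the law of $d_T$ is invariant under the stabilizer of $\alpha$ in the mapping class group.

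\section{The fine curve graph}
\label{sec:fine}

Fix a closed orientable surface $\Sigma$ of genus at least two. In this section the constants in $O(\cdot)$ may depend on $\Sigma$ and on the auxiliary choices below, but not on the space being embedded.

The vertices of $\C^\dagger(\Sigma)$ are the essential simple closed curves in $\Sigma$, and disjoint curves are adjacent. Its metric $d^\dagger$ is hyperbolic \cite{BHW}. We allow topological curves. This is harmless, because disjointness is preserved by small perturbations, so the smooth curves span an isometrically embedded, $1$-dense subgraph. For the same reason, if two curves miss a point $z$, then their distance in $\C(\Sigma-z)$ is at most their distance in $\C^\dagger(\Sigma)$.

Leininger and Schleimer \cite{LS} obtain a hyperbolic plane by pushing one marked point along a leaf of an invariant foliation. We push along a whole interval of leaves independently. Mann and Rosendal \cite{MR} have also used spaces of continuous functions to show that homeomorphism groups are large. The passage from a metric space to a hyperbolic cone over it goes back to Bonk--Schramm \cite{BS}.

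Let $\phi$ be a pseudo-Anosov homeomorphism of $\Sigma$. Give $\Sigma$ the associated flat metric, in which $\phi$ stretches vertical segments by $\lambda>1$. Fix an essential simple closed polygonal curve $c$, and put $c_n=\phi^{-n}(c)$ for $n\in\mathbb{Z}$. The distance from $c$ to $c_n$ in $\C(\Sigma)$ grows linearly \cite{MM1}. So $\phi$ acts loxodromically on $\C^\dagger(\Sigma)$, and there is $\tau>0$ with
\begin{equation}
\label{speed}
d^\dagger(c_n,c_{n'})=\tau|n-n'|+O(1).
\end{equation}

A homeomorphism $\psi$ isotopic to the identity has a unique lift $\tilde\psi$ to the universal cover that commutes with the deck group. The next lemma is in the spirit of the metric WPD property of Hensel and Le Roux \cite{HL}.

\begin{lem}
\label{displacement}
For each $R$ there are $L\in\mathbb{N}$ and $B>0$ with the following property. If $\psi$ is isotopic to the identity and moves both $c$ and $c_L$ by at most $R$ in $\C^\dagger(\Sigma)$, then $\tilde\psi$ moves every point by at most $B$.
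\end{lem}

\begin{proof}
We use acylindricity \cite[Theorem 1.3]{Tight}. There is $D$ such that, for any two curves at distance at least $D$ in the curve graph of the once-punctured surface, only finitely many mapping classes move both by at most $2R$. Choose $L$ so that $c$ and $c_L$ have distance at least $\max\{D,3\}$ in $\C(\Sigma)$. Adding a puncture does not decrease this distance. The complement of $c\cup c_L$ consists of finitely many polygonal discs $U$. Choose a point $z_U$ in each.

By continuity it is enough to bound the displacement at lifts of points $z$ for which both $z$ and $\psi(z)$ miss $c\cup c_L$. Say $z\in U$ and $\psi(z)\in U'$. Precompose $\psi$ with a homeomorphism supported in $U$, and postcompose it with one supported in $U'$, to obtain $\psi'$ with $\psi'(z_U)=z_{U'}$. The displacement of $\tilde\psi'$ at a lift of $z_U$ differs from that of $\tilde\psi$ at a lift of $z$ by an amount bounded in terms of $L$.

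In $\C(\Sigma-z_{U'})$, the curves $\psi'(c)$ and $\psi'(c_L)$ are within $R$ of $c$ and $c_L$ respectively. So for given $U$ and $U'$, any two such maps $\psi'$ differ by a mapping class of $\Sigma-z_U$ that moves both $c$ and $c_L$ by at most $2R$. Hence there are finitely many possibilities for $\psi'$ up to isotopy relative to $z_U$. Each of them determines the displacement at the lifts of $z_U$.
\end{proof}

Rescale the flat metric so that $\Sigma$ contains an embedded Euclidean rectangle $[0,1]\times[-2,2]$ without singular points, whose second factor is vertical. Let $E$ be the set of continuous functions $f\colon[0,1]\to[-1,1]$ that vanish at $0$ and $1$, with the supremum norm. For $f\in E$ define a homeomorphism $h_f$ by
\[
h_f(x,y)=\bigl(x,\;y+f(x)(1-|y|/2)\bigr)
\]
on the rectangle, and by the identity elsewhere. Put $\Phi(f,n)=h_f^{-1}(c_n)$.

\begin{lem}
\label{cone}
Let $f,f'\in E$ be distinct, and put $m=\log_\lambda(1/\|f-f'\|)$. Then for all $n,n'\in\mathbb{Z}$,
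\[
d^\dagger\bigl(\Phi(f,n),\Phi(f',n')\bigr)=\tau\bigl(n+n'-2\min\{n,n',m\}\bigr)+O(1).
\]
\end{lem}

\begin{proof}
Put $\Delta_j=d^\dagger(\Phi(f,j),\Phi(f',j))$ and $\psi_j=\phi^jh_fh_{f'}^{-1}\phi^{-j}$. Then $\Delta_{j+l}=d^\dagger(c_l,\psi_jc_l)$ for all $j$ and $l$. The lift $\tilde\psi_j$ moves points along vertical segments, which are geodesics. The longest of these has length $\lambda^j\|f-f'\|=\lambda^{j-m}$.

Fix a parallel copy of $c$ that is disjoint from $c$. If $\lambda^{j-m}$ is less than the flat distance between $c$ and this copy, then $\psi_jc$ misses the copy. So there is an integer $n_0=m+O(1)$ such that $\Delta_j\leq2$ for all $j\leq n_0$. By \eqref{speed}, the sequences $\Phi(f,\cdot)$ and $\Phi(f',\cdot)$ are geodesics of speed $\tau$ up to an additive error $O(1)$. This proves the lemma when $\min\{n,n'\}\leq n_0$.

Now suppose that $n,n'>n_0$. Let $P$ be the Gromov product of $\Phi(f,n)$ and $\Phi(f',n')$ based at $\Phi(f,n_0)$. We must show that $P=O(1)$. By hyperbolicity there is $R=O(1)$ such that $\Delta_j\leq R$ whenever $n_0\leq j\leq n_0+P/\tau-R$. Take $L$ and $B$ from Lemma~\ref{displacement}. If both $j$ and $j+L$ lie in this range, then the lemma applies to $\psi_j$ and gives $\lambda^{j-m}\leq B$. So the range has length $O(1)$, as required.
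\end{proof}

\begin{thm}
\label{fine}
Let $\Sigma$ be a closed orientable surface of genus at least two. There is $C=C(\Sigma)$ such that, for every separable Gromov hyperbolic metric space $X$ and every sufficiently small $a>0$, some map $\Psi\colon X\to\C^\dagger(\Sigma)$ satisfies
\[
\bigl|d^\dagger(\Psi(x),\Psi(y))-a\,d_X(x,y)\bigr|\leq C\qquad\text{for all }x,y\in X.
\]
In particular $\C^\dagger(\Sigma)$ does not embed coarsely in Hilbert space.
\end{thm}

\begin{proof}
We take $a\leq1$, so we may replace $X$ by a countable dense subset. Choose a base point $o$, and write $|x|=d_X(o,x)$ and $(x|y)$ for the Gromov product at $o$. Put $\epsilon=a\log\lambda/\tau$. If $a$ is small enough, then as in \eqref{frink} there is a metric $\rho$ on $X$ with
\[
\tfrac14e^{-\epsilon(x|y)}\leq\rho(x,y)\leq e^{-\epsilon(x|y)}\qquad\text{for }x\neq y.
\]

By the Banach--Mazur theorem, $(X,\rho)$ embeds isometrically in $C([1/3,2/3])$. We may assume that $o$ is sent to $0$. Extend each function affinely over $[0,1/3]$ and $[2/3,1]$ so that it vanishes at $0$ and $1$. Since $\rho\leq1$, this gives an isometric embedding $x\mapsto f_x$ of $(X,\rho)$ in $E$. Define
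\[
\Psi(x)=\Phi\bigl(f_x,\lfloor a|x|/\tau\rfloor\bigr).
\]
For $x\neq y$, the number $m$ in Lemma~\ref{cone} is $a(x|y)/\tau+O(1)$. As $(x|y)\leq\min\{|x|,|y|\}$, that lemma gives
\[
d^\dagger(\Psi(x),\Psi(y))=a\bigl(|x|+|y|-2(x|y)\bigr)+O(1)=a\,d_X(x,y)+O(1).
\]

For the last statement, take a countable connected graph that contains a sequence of expanders isometrically. It embeds coarsely in its combinatorial horoball, which is hyperbolic \cite{GM}. Let $X$ be this horoball.
\end{proof}

We remark that this has a consequence for surfaces of finite type. For a finite set $P\subset\Sigma$, the \textit{surviving curve graph} is the subgraph of $\C(\Sigma-P)$ spanned by the curves that remain essential in $\Sigma$, with its own path metric. These graphs are uniformly hyperbolic, by work of Rasmussen \cite{Rasmussen}; see \cite{BHW}. By \cite[Lemma 3.4]{BHW}, any finite set of pairwise transverse curves in $\C^\dagger(\Sigma)$ embeds isometrically in one of them. Theorem~\ref{fine} therefore shows that Theorem~\ref{trees} fails for this family, even though the analogue of Theorem~\ref{hyp} holds for it.

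\begin{thebibliography}{99}

\bibitem{AM} R.~J. Aliaga and R.~Medina, \textit{Nagata dimension, separation modulus and stochastic embeddings into trees}, arXiv:2611.15672.

\bibitem{Aougab} T.~Aougab, \textit{Uniform hyperbolicity of the graphs of curves}, Geom. Topol. \textbf{17} (2013), 2855--2875.

\bibitem{Bartal} Y.~Bartal, \textit{Probabilistic approximation of metric spaces and its algorithmic applications}, Proc. 37th IEEE Symposium on Foundations of Computer Science, 1996, 184--193.

\bibitem{BF} G.~Bell and K.~Fujiwara, \textit{The asymptotic dimension of a curve graph is finite}, J. Lond. Math. Soc. (2) \textbf{77} (2008), 33--50.

\bibitem{BB} M.~Bestvina and K.~Bromberg, \textit{On the asymptotic dimension of the curve complex}, Geom. Topol. \textbf{23} (2019), 2227--2276.

\bibitem{BS} M.~Bonk and O.~Schramm, \textit{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000), 266--306.

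\bibitem{BHW} J.~Bowden, S.~Hensel and R.~Webb, \textit{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. \textbf{35} (2022), 211--231.

\bibitem{Tight} B.~H. Bowditch, \textit{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008), 281--300.

\bibitem{Bowditch} B.~H. Bowditch, \textit{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014), 269--280.

\bibitem{CRS} M.~Clay, K.~Rafi and S.~Schleimer, \textit{Uniform hyperbolicity of the curve graph via surgery sequences}, Algebr. Geom. Topol. \textbf{14} (2014), 3325--3344.

\bibitem{Frink} A.~H. Frink, \textit{Distance functions and the metrization problem}, Bull. Amer. Math. Soc. \textbf{43} (1937), 133--142.

\bibitem{Gartland} C.~Gartland, \textit{Hyperbolic metric spaces and stochastic embeddings}, arXiv:2406.10986.

\bibitem{GM} D.~Groves and J.~F. Manning, \textit{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008), 317--429.

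\bibitem{HL} S.~Hensel and F.~Le Roux, \textit{Rotation sets and axes in the fine curve graph for torus homeomorphisms}, preprint.

\bibitem{HPW} S.~Hensel, P.~Przytycki and R.~C.~H. Webb, \textit{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. \textbf{17} (2015), 755--762.

\bibitem{Hume} D.~Hume, \textit{Embedding mapping class groups into finite products of trees}, arXiv:1207.2132.

\bibitem{Kida} Y.~Kida, \textit{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no.~916.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos, \textit{Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields}, J. ACM \textbf{49} (2002), 616--639.

\bibitem{KL} R.~Krauthgamer and J.~R. Lee, \textit{Algorithms on negatively curved spaces}, Proc. 47th IEEE Symposium on Foundations of Computer Science, 2006, 119--132.

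\bibitem{LS} C.~J. Leininger and S.~Schleimer, \textit{Hyperbolic spaces in Teichm\"uller spaces}, J. Eur. Math. Soc. \textbf{16} (2014), 2669--2692.

\bibitem{Luo} F.~Luo, \textit{Automorphisms of the complex of curves}, Topology \textbf{39} (2000), 283--298.

\bibitem{MR} K.~Mann and C.~Rosendal, \textit{Large-scale geometry of homeomorphism groups}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 2748--2779.

\bibitem{MM1} H.~A. Masur and Y.~N. Minsky, \textit{Geometry of the complex of curves. I. Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem{MM2} H.~A. Masur and Y.~N. Minsky, \textit{Geometry of the complex of curves. II. Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{PS} P.~Przytycki and A.~Sisto, \textit{A note on acylindrical hyperbolicity of mapping class groups}, Hyperbolic geometry and geometric group theory, Adv. Stud. Pure Math. \textbf{73} (2017), 255--264.

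\bibitem{Rasmussen} A.~J. Rasmussen, \textit{Uniform hyperbolicity of the graphs of nonseparating curves via bicorn curves}, Proc. Amer. Math. Soc. \textbf{148} (2020), 2345--2357.

\bibitem{Webb} R.~C.~H. Webb, \textit{A short proof of the bounded geodesic image theorem}, arXiv preprint, January 2013.

\end{thebibliography}

\end{document}
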